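# Infinitely many invariant minimal hypersurfaces in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a compact Lie group act isometrically, with cohomogeneity at least three, on a closed Riemannian manifold. We prove that there are infinitely many invariant embedded minimal hypersurfaces, each smooth outside a set of codimension seven. The dimension, the metric and the orbit types are arbitrary. For the trivial group, this extends Song's solution of Yau's conjecture to all metrics in dimensions eight and higher.

## 1. Introduction

Let $(M^{n+1},g)$ be a closed connected smooth Riemannian manifold, and let $G$ be a compact Lie group acting on it by isometries. The group may be disconnected or trivial. The *cohomogeneity* is the least codimension of an orbit. The prefix "$G$-" means $G$-invariant.

Call an $n$-varifold *regular* if it is stationary and integral, and its support is a smooth embedded hypersurface outside a closed set of Hausdorff dimension at most $n-7$ (empty if $n\le6$). A *minimal hypersurface* is the support of a nonzero regular varifold in $M$.

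**Theorem A.** *If the cohomogeneity is at least $3$, then $M$ contains infinitely many distinct $G$-invariant minimal hypersurfaces.*

**Corollary B.** *Every closed Riemannian manifold of dimension $n+1\ge3$ contains infinitely many minimal hypersurfaces that are smooth and embedded outside a set of dimension at most $n-7$.*

### Previous results

Liu [Liu] proved that *one* invariant minimal hypersurface exists when $G$ is connected, $M$ is orientable, and the cohomogeneity is not $0$ or $2$. T. Wang [Wa1, Wa2] obtained infinitely many for positive Ricci curvature and for generic metrics, under restrictions on the orbits. Caju, Gaspar and Marx-Kuo [CGM] developed an equivariant Allen–Cahn existence theory.

The best result I know for arbitrary metrics is due to X. Li and T. Wang [LW]. It gives infinitely many invariant minimal hypersurfaces provided
$$3\le\operatorname{codim}(G\cdot x)\le7\qquad\text{for every }x\in M.\tag{$\star$}$$

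For trivial $G$ and $3\le n+1\le7$, infinitude is Song's theorem [So], which followed work of Marques–Neves [MN] and Irie–Marques–Neves [IMN]. For $n+1\ge8$, Y. Li [Li] proved it for *generic* metrics. As noted in [LW, §1.2], the obstacle in higher dimensions is that Song attaches cylinders along stable minimal hypersurfaces, which may now be singular.

### What is new

Theorem A removes the upper bound in $(\star)$. It contains the infinitude theorem of [LW], since under $(\star)$ an invariant set of dimension at most $n-7$ is empty. Corollary B removes the genericity assumption of [Li].

The remaining hypothesis cannot be weakened. In cohomogeneity one, the equator is the only $SO(n+1)$-invariant minimal hypersurface of the round $S^{n+1}$. In cohomogeneity two, let $T^{n-1}$ act on $E\times T^{n-1}$, where $E$ is one of Morse's ellipsoids with exactly three simple closed geodesics. There are then exactly three invariant minimal hypersurfaces.

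### Method

We follow Song's scheme: assume finiteness, cut $M$ down to a core, attach long cylinders, and reach an arithmetic contradiction. Two new steps handle a singular boundary.

- Proposition 4.6 approximates the boundary of the core by smooth level sets of a strictly mean convex function. These level sets are graphs over large parts of the regular set. We attach the cylinders to them.
- Lemma 3.1 shows that limits of the resulting min-max hypersurfaces cannot touch the singular boundary.

The first step draws on Gromov's use of bubbles to construct mean convex functions [Gr], White's $(m,h)$-sets [Wh], and Hahn–Banach duality in the style of Harvey–Lawson [HL1, HL2]. For min-max we use the Allen–Cahn energy, as in [Gua, GG, CGM].

From now on the cohomogeneity is at least $3$, so $n\ge2$.

## 2. Preliminaries

We write $|\Sigma|$ for area and $[\Sigma]$ for the multiplicity one varifold. The letter $P$ denotes a tangent hyperplane, and $\delta V(X)=\int\operatorname{div}_PX\,dV$. A stationary varifold $V$ is *stable* in an open set $O$ if the second variation is nonnegative for compactly supported normal variations of every two-sided open subset of $\operatorname{Reg}V\cap O$.

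### 2.1 Quoted results

**(Q1)** We use standard geometric measure theory [Si, Ma], including the monotonicity formula and Allard's compactness and regularity theorems. In particular, when integral varifolds with uniformly bounded mean curvature converge, their supports converge locally in the Hausdorff sense.

A local minimizer of $\operatorname{Per}-h\operatorname{vol}$ has an open representative $E$ whose boundary is the support of its perimeter measure. We always use this representative. The boundary has generalized mean curvature $h$ and is smooth outside a set of dimension at most $n-7$.

**(Q2)** If the support of a stationary varifold lies locally on one side of a smooth minimal hypersurface and touches it at $x$, then it contains a neighborhood of $x$ in that hypersurface [SW]. If the supports of two stationary integral $n$-varifolds meet in an $\mathcal H^{n-2}$-null set, then they are disjoint ([Il]; see also [Wi, Theorem 19.1]).

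**(Q3)** Let $V$ be a stationary integral varifold that is stable in $O$. By [Wi], it is regular in $O$ if either of the following holds:

- $\mathcal H^{n-1}(\operatorname{Sing}V\cap O)=0$;
- no tangent cone at a point of $O$ is supported on three or more half-hyperplanes with a common boundary.

A limit of regular stable varifolds of bounded mass is regular and stable, also when the metrics vary and converge smoothly [SS].

**(Q4)** Fix a smooth even function $\Psi$ equal to $(1-u^2)^2/4$ on $[-2,2]$, with $1\le\Psi''\le C$ outside this interval. Put
$$e_\varepsilon(u)=\frac\varepsilon2|\nabla u|^2+\frac{\Psi(u)}\varepsilon,\qquad \mathbf E_\varepsilon(u)=\frac1{c_\Psi}\int e_\varepsilon(u),\qquad c_\Psi=\int_{-1}^1\sqrt{2\Psi}.$$
Let $u_k$ be critical points of $\mathbf E_{\varepsilon_k}$ on a manifold without boundary, not necessarily complete. Assume $\varepsilon_k\to0$, $|u_k|\le1$, and bounded energy.

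Along a subsequence, the energy measures converge locally to $\|V\|$, where $V$ is stationary and integral. Off $\operatorname{spt}V$, the $u_k$ converge to a locally constant function $u_\infty=\pm1$. The multiplicity of $V$ is even almost everywhere off the jump set of $u_\infty$ [HT]. If the $u_k$ are stable in $O$, then $V$ is regular and stable in $O$ [TW]. See [Gua] for the Riemannian versions of these local results.

### 2.2 Removable sets and compactness

The first lemma uses the Riesz kernel; compare [HL2]. It needs no density bound.

**Lemma 2.1.** *Let $K\subset M$ be compact with $\dim K\le n-7$. A varifold of finite mass on $M\setminus K$ that is stationary there is stationary in $M$.*

*Proof.* We may assume $n\ge7$. Put $\alpha=n-3$. Let $\varrho(x,y)$ be smooth, positive off the diagonal, and equal to $\operatorname{dist}^2$ near it. For $k_{y,r}=(r^2+\varrho(\cdot,y))^{-\alpha/2}$ we have, near $y$,
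$$\operatorname{tr}_P\nabla^2k_{y,r}\le\tfrac\alpha2(r^2+\varrho)^{-\alpha/2-1}\big(-2n+2\alpha+4+O(\varrho)\big)<0.$$
So $\operatorname{tr}_P\nabla^2k_{y,r}\le C$ on $M$, uniformly in $y$ and $r$.

Cover $K$ by finitely many balls $B_{r_j}(y_j)$ with $y_j\in K$ and $\sum r_j^\alpha<\eta$. Put $v=2^{1+\alpha/2}\sum r_j^\alpha k_{y_j,r_j}$. Then $v\ge2$ near $K$ and $\operatorname{tr}_P\nabla^2v\le C\eta$. Also $v\to0$ off $K$ as $\eta\to0$.

Let $\beta$ be smooth and nonincreasing, with $\beta(0)=1$ and $\beta=0$ on $[1,\infty)$. Testing stationarity with $\beta(v)\nabla v$ gives $\int|\beta'(v)||\nabla^Pv|^2\,dV\le C\eta$. Hence $\int|\nabla^P\beta(v)|\,dV\to0$. For any smooth $X$, now let $\eta\to0$ in $\delta V(\beta(v)X)=0$. ∎

Let $\Sigma$ be a minimal hypersurface. By the lemma, each component of $\operatorname{Reg}\Sigma$ defines a stationary varifold in $M$. There are finitely many components by monotonicity, and their closures are disjoint by (Q2). So each component of $\Sigma$ is a minimal hypersurface with connected regular part.

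A $G$-set is *$G$-connected* if its quotient by $G$ is connected; *$G$-components* are defined accordingly. Let $\mathcal M$ be the set of $G$-connected minimal $G$-hypersurfaces. Every regular $G$-varifold in $M$ is an integer combination of finitely many disjoint members of $\mathcal M$.

A $G$-invariant varifold or Allen–Cahn solution has *property $(I_p)$* if it is stable in at least one of any $p+1$ disjoint open $G$-sets.

**Lemma 2.2.** *Work in a Riemannian $G$-manifold without boundary whose orbits have codimension at least $3$. Let $V$ be a limit either of $G$-invariant solutions as in (Q4), or of regular $G$-varifolds of bounded mass for smoothly converging $G$-metrics. If all terms have property $(I_p)$, then $V$ is a regular $G$-varifold with property $(I_p)$.*

*Proof.* If infinitely many terms are stable in $O$, then $V$ is regular and stable in $O$, by (Q3) or (Q4). So among any $p+1$ disjoint open $G$-sets there is one in which $V$ is regular and stable. Thus $V$ has property $(I_p)$ and is regular outside at most $p$ orbits.

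Let $B$ be one of these orbits. Then $V$ is stable in some punctured tube about $B$, since otherwise it would be unstable in $p+1$ disjoint invariant annuli. As $\mathcal H^{n-2}(B)<\infty$, the set $B\cap\operatorname{Reg}V$ has zero capacity in $\operatorname{Reg}V$. So $V$ is stable in the whole tube. Its singular set is $\mathcal H^{n-1}$-null, and (Q3) applies. ∎

### 2.3 Sides

Let $\Sigma\in\mathcal M$ and $d=\operatorname{dist}(\cdot,\Sigma)$. Let $\widehat\Sigma$ be the unit normal bundle of $\operatorname{Reg}\Sigma$. It has at most two $G$-components.

Every $G$-component of $\{0<d<r\}$ has a regular point of $\Sigma$ in its closure. Otherwise it would be open and closed in the $G$-connected set $\{d<r\}\setminus\operatorname{Sing}\Sigma$. Hence $\{0<d<r\}$ has one or two $G$-components. Their number is monotone in $r$, so it is constant for small $r$.

We denote these $G$-components by $C_e(r)$ and call the labels $e$ the *sides* of $\Sigma$. Let $\widehat\Sigma_e$ be the set of normals pointing into $C_e(r)$, and put $|e|=|\widehat\Sigma_e|$. All sides of $\Sigma$ have the same area
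$$a(\Sigma)=\begin{cases}|\Sigma|&\text{if $\Sigma$ has two sides,}\\2|\Sigma|&\text{if $\Sigma$ has one side.}\end{cases}$$
For $R\Subset\widehat\Sigma_e$ we use Fermi coordinates $(y,s)\mapsto\exp(sy)$ on $R\times[0,s_R)$. Here $s_R>0$ may be taken as small as we wish, and $d=s$.

A *collar set* in $C_e(r)$ is a set $E$ with $C_e(r')\subset E\subset C_e(r)$ for some $r'>0$. Its boundary and perimeter are taken in $M\setminus\Sigma$. The side $e$ is *minimizing* if, for some $r$, every collar set in $C_e(r)$ has perimeter at least $|e|$.

**Lemma 2.3.**

(a) *For all small $r,\eta>0$ there is a collar set in $C_e(r)$ with perimeter at most $|e|+\eta$.*

(b) *Suppose $E_k\supset C_e(r_k)$ with $r_k>0$, and $\operatorname{vol}(E_k\cap C_e(r))\to0$ for some $r>0$. Then $\liminf\operatorname{Per}(E_k;R\times(0,s))\ge|R|$ for all open $R\Subset\widehat\Sigma_e$ and all small $s>0$.*

*Proof.* (a) Choose finitely many small balls $B_j$, centered on $\operatorname{Sing}\Sigma$, whose concentric half-balls cover $\operatorname{Sing}\Sigma$, with $\sum|\partial B_j|<\eta/2$. Take $C_e(r)\cap(\{d<s\}\cup\bigcup B_j)$ with $s$ small. Outside the closed balls, its boundary lies in $R\times\{s\}$ for a fixed compact $R\subset\widehat\Sigma_e$.

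(b) For all $y\in R$ outside a set of measure $o(1)$, the function $1_{E_k}(y,\cdot)$ has variation at least $1$ on $(0,s)$. This gives the lower bound $(1-Cs)|R|$. The same argument applies to every smaller $s$. ∎

## 3. The core

**From now on we assume, for a contradiction, that $\mathcal M$ is finite.**

A *region* is a $G$-component $W$ of the complement of a disjoint, possibly empty, family of members of $\mathcal M$. Its *ends* are the sides $e$ of those members with $C_e(r)\subset W$ for small $r$. There are finitely many regions, and $M$ is the only one without ends.

A *normal field* on $W$ is a vector field $X=\xi\,\partial_s$ in a Fermi chart of an end, with $0\le\xi\in C_c^\infty(R\times[0,s_R))$. It need not vanish at $s=0$.

**Lemma 3.1.** *Let $V_k$ be varifolds of bounded mass in a region $W$. Suppose they converge locally in $W$ to a varifold $V$ that is stationary and integral in $W$. Suppose also that*
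$$\liminf_k\delta V_k(X)\ge0\quad\text{for every normal field }X.\tag{3.1}$$
*Then $\operatorname{spt}V$ is a compact subset of $W$.*

*Proof.* In a Fermi chart put $\vartheta=|\nabla^Ps|$. Since $\{s=0\}$ is minimal, $|\operatorname{tr}_P\nabla^2s|\le C(s+\vartheta^2)$.

By approximation, (3.1) applies to $X=\zeta(y)^2(r-s)_+^2\,\partial_s$ for $\zeta\in C_c^\infty(R)$. For small $r$, Young's inequality gives
$$\operatorname{div}_PX\le-\zeta^2(r-s)_+\vartheta^2+Cr^3.$$
Consequently
$$\int_{\{0<s<r/2\}}\zeta^2\vartheta^2\,dV\le Cr^2.\tag{3.2}$$

Extend $V$ by zero to $M$. A small ball $B$ about a regular point $x$ of $\partial W$ is cut by $\partial W$ into two open halves. Let $V'$ be the restriction of $V$ to one of them. Given a vector field $Y$ compactly supported in $B$, cut it off at scale $r$ near $\{s=0\}$. By (3.2) and Cauchy–Schwarz, the derivative of the cutoff contributes to the first variation at most
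$$\frac Cr\int_{\{0<s<r\}}\vartheta\,dV'\le C\,\|V'\|(\{0<s<r\})^{1/2}\longrightarrow0.$$
So $V'$ is stationary in $B$.

Suppose $x\in\operatorname{spt}V'$. By (Q2), $\operatorname{spt}V'$ contains an open piece of $\partial W$. A stationary integral varifold has density at least $1$ at every point of its support. Hence $\|V'\|(\partial W)>0$, which is false.

Thus $\operatorname{spt}V$ meets $\partial W$ only in $\operatorname{Sing}\partial W$. By Lemma 2.1, $V$ is stationary in $M$. By (Q2), its support is disjoint from $\partial W$. ∎

For an end $e$ of $W$, let $\mathcal A(W,e)$ be the class of sets $E\subset W$ that, for some $r>0$, contain $C_e(r)$ and avoid $C_{e'}(r)$ for all other ends $e'$. Boundaries and perimeters are taken in $W$. Let $m(W,e)$ be the infimum of the perimeter on this class.

**Lemma 3.2.** *Let $E_k\in\mathcal A(W,e)$ be $G$-sets. Assume one of the following:*

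1. *$\operatorname{Per}(E_k)\to m(W,e)$;*
2. *$E_k\subset C_e(\rho)$ with $\rho$ small, $\operatorname{Per}(E_k)\to|e|$, and all collar sets in $C_e(2\rho)$ have perimeter at least $|e|$.*

*Then a subsequence converges in $L^1$ to a $G$-set $E$ whose boundary is empty or is a (compact) minimal $G$-hypersurface contained in $W$. In case 1, $E$ minimizes perimeter under compactly supported changes in $W$.*

*Proof.* The sequence is minimizing in a class that is closed under compactly supported changes in $W$, respectively in $C_e(2\rho)$. The usual cut-and-paste argument shows that a subsequential limit $E$ minimizes perimeter under such changes, and that the perimeter measures converge locally. By Reshetnyak's theorem, $[\partial E_k]\to[\partial E]$ locally in $W$. The limit is regular in $W$ by (Q1).

Flow $E_k$ for a short time $t>0$ along a normal field $X$. If $X$ is based on the end $e$, add the vacated layer to the set. The result is a competitor, so
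$$\lim_j\operatorname{Per}(E_j)\le\operatorname{Per}(E_k)+t\,\delta[\partial E_k](X)+Ct^2.$$
Letting $k\to\infty$ and then $t\to0$ gives (3.1). Apply Lemma 3.1. ∎

We will use the following remark twice. If $\operatorname{Per}-h\operatorname{vol}$ is minimized between two $G$-invariant obstacles, then the union of two minimizers is a minimizer, by submodularity. So there is a largest minimizer, and it is $G$-invariant.

**Lemma 3.3.** *Suppose a region $W$ contains no member of $\mathcal M$ all of whose sides are minimizing. Then every non-minimizing end $e$ of $W$ satisfies*
$$|e|>\sum_{e'\ne e}|e'|,$$
*where the sum is over the other ends of $W$.*

*Proof.* Minimize in $\mathcal A(W,e)$ with $r$ fixed and let $r\to0$. By the remark, this gives a $G$-invariant minimizing sequence. Let $E$ be its limit, as in Lemma 3.2.

Suppose $\partial E$ has a $G$-component $\Gamma$. It has two sides, one inside $E$ and one outside. Adding a thin outer collar set $E'$ to $E$, or removing a thin inner one, changes the perimeter by $\operatorname{Per}(E')-|\Gamma|$. So both sides are minimizing, contrary to hypothesis.

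Hence $E=\emptyset$ or $E=W$. Lemma 2.3(b), applied to the sets or to their complements, gives
$$m(W,e)\ge\min\Big(|e|,\sum_{e'\ne e}|e'|\Big).$$
Since $e$ is not minimizing, $m(W,e)<|e|$. The claim follows. ∎

**Proposition 3.4.** *There is a region $U$, all of whose ends are minimizing, such that $\mathcal M_U=\{\Gamma\in\mathcal M:\Gamma\subset U\}$ has these properties:*

(i) *any two members of $\mathcal M_U$ intersect;*

(ii) *$a(\Gamma)>|e|$ for every $\Gamma\in\mathcal M_U$ and every end $e$ of $U$.*

*Proof.* Consider the regions all of whose ends are minimizing; $M$ is one. Choose such a region $U$ that is minimal under inclusion.

No $\Gamma\in\mathcal M_U$ has all its sides minimizing, since we could otherwise cut along it. So Lemma 3.3 applies to every region $W\subsetneq U$. Such a region has at most one non-minimizing end by the lemma, and at least one by the minimality of $U$.

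Let $\Gamma\in\mathcal M_U$, and let $W$ be a $G$-component of $U\setminus\Gamma$. Its non-minimizing end is a side of $\Gamma$. So $a(\Gamma)$ exceeds the area of every other end of $W$. This proves (ii). It also shows that no second side of $\Gamma$ is an end of $W$. Hence every side of $\Gamma$ is non-minimizing.

If $\Gamma_1,\Gamma_2\in\mathcal M_U$ were disjoint, then some $G$-component of $U\setminus(\Gamma_1\cup\Gamma_2)$ would be adjacent to both, because $U$ is $G$-connected. It would have two non-minimizing ends. This proves (i). ∎

Fix this $U$. Define the closed discrete set
$$\mathcal S=\{0\}\cup\{m\,a(\Gamma):\ \Gamma\in\mathcal M_U,\ m=1,2,\dots\}.$$

## 4. Smooth barriers near a singular end

In this section $e$ is an end of $U$ and a side of $\Sigma\in\mathcal M$. Write $C(r)=C_e(r)$ and $Q(r)=\overline{C(r)}$, so that $\Sigma\subset Q(r)$. Fix $\rho>0$ so small that:

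- all collar sets in $C(2\rho)$ have perimeter at least $|e|$;
- $C(2\rho)$ contains no member of $\mathcal M$, and it contains points with $d>\rho$;
- $2\rho<\operatorname{inj}M$, and the sets $C_{e'}(2\rho)$ for the ends $e'$ of $U$ are disjoint subsets of $U$.

Fix also a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$.

### 4.1 $h$-sets

For a smooth function $f$, put
$$\mathcal Lf(x)=\min_P\operatorname{tr}_P\nabla^2f(x).$$
This operator is superadditive, and $\mathcal L(\chi\circ f)\ge\chi'(f)\,\mathcal Lf$.

Let $h\ge0$. Following White [Wh], call a compact set $Z$ an *$h$-set* if $\mathcal Lf(x)\le h|\nabla f(x)|$ whenever $f|_Z$ has a local maximum at $x$. It suffices to test strict maxima, since we can subtract $\operatorname{dist}(\cdot,x)^4$.

If $\nabla f(x)\ne0$ at such a maximum, apply the definition to $f+\Lambda(f-f(x))^2$ and let $\Lambda\to\infty$. This gives
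$$\operatorname{tr}_{(\nabla f)^\perp}\nabla^2f(x)\le h|\nabla f(x)|.\tag{4.1}$$

**Lemma 4.1** (compare [Wh]).

(a) *The support of a compactly supported varifold with mean curvature bounded by $h$ is an $h$-set.*

(b) *The closure of a union of $h$-sets is an $h$-set. So is a decreasing intersection of $h_k$-sets with $h_k\to h$.*

(c) *Let $\operatorname{Ric}\ge-\kappa$ with $\kappa\ge0$, and let $d_Z$ be the distance to an $h$-set $Z$. Then $\Delta d_Z\le h+\kappa d_Z$ in the sense of distributions on $\{0<d_Z<\operatorname{inj}M\}$.*

*Proof.* (a) Suppose the inequality fails at a strict local maximum $x$. Take $b$ slightly less than $f(x)$, and localize $X=\chi(f-b)\nabla f$ near $x$. Then $\delta V(X)>h\int|X|\,d\|V\|$, a contradiction.

(b) A strict local maximum on the limit set is a limit of local maxima on the approximating sets.

(c) Let a smooth function $\phi$ touch $d_Z$ from below at $x$. Let $\gamma:[0,t]\to M$ be a unit speed shortest geodesic from $Z$ to $x$, and put $z=\gamma(0)$. Since $\phi$ also touches $\operatorname{dist}(\cdot,z)$ from below, $\nabla\phi(x)=\gamma'(t)$ and $\nabla^2\phi(\gamma',\gamma')\le0$ at $x$.

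Extend $v\in T_zM$ to a parallel field along $\gamma$. Let $\ell(v)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}v(s)$. The function
$$f(\exp_zv)=\phi(\exp_xv(t))-\ell(v)$$
has a local maximum on $Z$ at $z$, and $\nabla f(z)=\gamma'(0)$. By (4.1) and the second variation of length,
$$\operatorname{tr}_{\gamma'(t)^\perp}\nabla^2\phi(x)+\int_0^t\operatorname{Ric}(\gamma',\gamma')\le h.$$
So $\Delta\phi(x)\le h+\kappa t$. This is the claimed inequality in the viscosity sense, which is equivalent to the distributional sense [Is]. ∎

### 4.2 Bubbles

**Lemma 4.2.** *For each $\eta\in(0,\rho/2)$ there is $\sigma=\sigma(\eta)\in(0,\eta)$ with the following property. Let $0\le h<h'\le\sigma$, and let $Z$ be a $G$-invariant $h$-set with $\Sigma\subset Z\subset Q(\sigma)$. Then there is an open $G$-invariant collar set $E=E(Z,h')$ such that:*

(i) *$Z\setminus\Sigma\subset E\subset C(\eta)$ and $\operatorname{Per}(E)\le|e|+\eta$;*

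(ii) *$E$ minimizes $\operatorname{Per}-h'\operatorname{vol}$ under all changes supported in some neighborhood of $\partial E$;*

(iii) *$\operatorname{Per}(E)\le\operatorname{Per}(E')$ whenever $E\subset E'\subset C(\rho)$.*

*Proof.* Put $O_s=\{x\in C(\rho):d_Z(x)<s\}$. Choose $t\in(0,\sigma)$ with $h'':=h+2\kappa t<h'$. Then $C(t)\subset O_t\subset O_{2t}\subset C(3\sigma)$. Let $E$ be the largest minimizer of $\operatorname{Per}-h'\operatorname{vol}$ subject to $O_t\subset E\subset C(\rho)$. It is $G$-invariant and satisfies (iii).

*The outer obstacle is not touched.* As $\sigma\to0$, every fixed collar set in $C(\rho)$ becomes a competitor. So $\operatorname{Per}(E)\to|e|$ by Lemma 2.3(a), uniformly in the data. By Lemma 3.2 and the choice of $\rho$, every $L^1$ limit has empty boundary and is therefore empty. Thus $\operatorname{vol}(E)\to0$ uniformly.

When $3\sigma<\eta/4$, we may remove from $E$ any ball of radius less than $\eta/4$ centered in $\{d\ge\eta/2\}$. The standard density estimate then gives $\operatorname{vol}(E)\ge c(\eta)>0$, unless $E\subset C(\eta/2)$ up to a null set. So this inclusion holds for small $\sigma$.

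*The inner obstacle is not touched.* Comparison with $E\cup O_s$ gives, for almost every $s<2t$,
$$\operatorname{Per}(E;O_s)+h'\operatorname{vol}(O_s\setminus E)\le\mathcal H^n(\partial O_s\setminus E).$$
By the coarea formula,
$$\int_0^{2t}\big(\operatorname{Per}(E;O_s)+h'\operatorname{vol}(O_s\setminus E)\big)\,ds\le\operatorname{vol}(O_{2t}\setminus E).$$

On the other hand, test $\Delta d_Z\le h''$ on $C(\rho)$ with $(2t-d_Z)_+u_j$. Here the $u_j\ge0$ are smooth, vanish on $O_{t/2}$, and converge strictly in $BV$ to $1-1_E$. In the limit,
$$\operatorname{vol}(O_{2t}\setminus E)\le\int_0^{2t}\big(\operatorname{Per}(E;O_s)+h''\operatorname{vol}(O_s\setminus E)\big)\,ds.$$
Since $h''<h'$, we conclude that $O_{2t}\subset E$ up to a null set. So $\partial E$ stays away from both obstacles, and (i) and (ii) follow. ∎

Fix $\sigma_e=\sigma(\rho/4)$ and $Q=Q(\sigma_e)$. By Lemma 4.1 there is a largest $h$-set $K_h$ contained in $Q$. It is $G$-invariant, it contains $\Sigma$, and
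$$K_h=\bigcap_{h'>h}K_{h'}.\tag{4.2}$$

**Lemma 4.3.** $K_0=\Sigma$.

*Proof.* Let $E_k=E(K_0,h_k)$ with $h_k\downarrow0$. A subsequence of $[\partial E_k]$ converges locally in $U$ to a stationary integral $G$-varifold $V$ supported in $Q(\rho/4)$. We first show that $V$ is regular in $U$.

By (ii), the second variation of the area of $\partial E_k$ along any fixed vector field compactly supported in $U$ is at least $-Ch_k$. This quantity is continuous under varifold convergence, so $V$ is stable.

Suppose a tangent cone of $V$ is $\mathbf C=\sum m_j[H_j]$, with at least three distinct half-hyperplanes $H_j$ sharing a boundary. By stationarity, all wedges between consecutive $H_j$ have angle less than $\pi$. A diagonal sequence of rescalings of $\partial E_k$ converges to $\mathbf C$, and the supports converge too. After passing to a subsequence, each open wedge is either *full* or *empty*: its compact subsets eventually lie inside, or outside, the rescaled $E_k$.

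Let $D$ be a bounded convex open set whose boundary meets $\operatorname{spt}\mathbf C$ in an $\mathcal H^n$-null set. By (iii), the rescaled sets satisfy $\operatorname{Per}(E_k;D)\le\mathcal H^n(\partial D\setminus E_k)$. Therefore
$$\|\mathbf C\|(D)\le\mathcal H^n(\partial D\cap\text{empty wedges}).\tag{4.3}$$
In particular some wedge is empty. Say it lies between $H_1$ and $H_2$.

For $j=1,2$, put $o_j=1$ if the other wedge adjacent to $H_j$ is also empty, and $o_j=0$ otherwise. If $m_j=1$, then by Allard's theorem $\partial E_k$ is a single graph near an interior point of $H_j$, so $o_j=0$. Hence $m_j\ge1+o_j$ in all cases.

In the plane normal to the common boundary, take the triangle with unit sides along $H_1$ and $H_2$. Its third side has length $b<2$. Apply (4.3) to the product of the $\beta$-neighborhood of this triangle with a ball $B_T^{n-1}$. Divide by the volume of the ball, let $T\to\infty$, and then let $\beta\to0$. We obtain $m_1+m_2\le b+o_1+o_2$, a contradiction. So $V$ is regular in $U$ by (Q3).

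Since $h_k\to0$, condition (3.1) holds. So $\operatorname{spt}V$ is compact in $U$. As $C(2\rho)$ contains no member of $\mathcal M$, we get $V=0$. Thus $\partial E_k$ leaves every compact subset of $U$.

A point of $K_0\setminus\Sigma$ would lie in every $E_k$. It could be joined, by a path in the $G$-connected set $C(2\rho)$, to a point with $d>\rho$. This path would meet every $\partial E_k$, which is impossible. ∎

**Lemma 4.4.** *Let $R\Subset\widehat\Sigma_e$ be open and $G$-invariant. For all small $h>0$, the set $K_h$ contains $C(t)$ for some $t>0$, and*
$$K_h\cap(R\times(0,s_R))=\{0<s\le w(y)\}.$$
*Here $w$ is smooth, positive and $G$-invariant on a neighborhood of $\overline R$. Its graph has mean curvature $h$, computed as the divergence of the upward normal.*

*Proof.* By (4.2) and Lemma 4.3, $K_h\to\Sigma$ as $h\to0$. So for $h<h'<2h$, the sets $E=E(K_h,h')$ satisfy Lemma 4.2(i) with $\eta=\eta(h)\to0$.

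The closure $\overline E=\Sigma\cup E\cup\partial E$ is an $h'$-set. This follows from Lemma 4.1(a) at points of $\Sigma\cup\partial E$, and is immediate at interior points. Therefore
$$K_h\subset\overline E\subset K_{h'}.\tag{4.4}$$
In the same way $E(\Sigma,h)\subset K_h$, which gives $C(t)\subset K_h$.

As $h\to0$ we have $\operatorname{Per}(E)\to|e|$. Together with the local lower bounds of Lemma 2.3(b), this shows that $\partial E$ converges to $\widehat\Sigma_e$ with multiplicity one in each Fermi chart.

By Allard's theorem and elliptic estimates, for small $h$ the set $E$ is a subgraph over a neighborhood of $\overline R$. The smooth bounds on the graph are independent of $h'\in(h,2h)$. Now let $h'\downarrow h$ and use (4.2) and (4.4). ∎

### 4.3 Smoothing by duality

**Lemma 4.5.** *Let $K=K_h$ with $h>0$ small, and let $B\subset Q\setminus K$ be compact. There is a $G$-invariant $f\in C^\infty(M)$ with*
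$$f<0\text{ on }K,\qquad f>0\text{ on }B,\qquad\mathcal Lf>0\text{ on }D:=\overline{Q\setminus K}.$$

*Proof.* We may assume that $B$ is $G$-invariant. The three conditions are preserved by averaging over $G$, so we need not require $f$ to be invariant.

Let $\operatorname{Gr}(D)$ be the bundle of hyperplanes over $D$. Consider the linear map
$$C^\infty(M)\to C^0\big(\operatorname{Gr}(D)\sqcup K\sqcup B\big),\qquad f\mapsto(\operatorname{tr}_P\nabla^2f,\,-f,\,f).$$
Suppose its image misses the open cone of positive functions. By Hahn–Banach there are nonnegative measures $V,\mu,\lambda$ on $\operatorname{Gr}(D),K,B$, not all zero, such that
$$\int\operatorname{tr}_P\nabla^2f\,dV-\int f\,d\mu+\int f\,d\lambda=0\qquad\text{for all }f.\tag{4.5}$$
Put $Z=\operatorname{spt}\|V\|\cup\operatorname{spt}\lambda\subset D$.

We claim that $\mathcal L\phi(x)\le0$ whenever $\phi|_Z$ has a local maximum at a point $x\notin\operatorname{spt}\mu$. Suppose not. Make the maximum strict, take $b$ slightly less than $\phi(x)$, and localize $f=\chi(\phi-b)$ near $x$. Then $f$ vanishes on $\operatorname{spt}\mu$. Both $f$ and $\mathcal Lf$ are nonnegative on $Z$ and positive near $x$. This contradicts (4.5).

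By the claim, $Z\cup K$ is an $h$-set in $Q$. So $Z\subset K$ by maximality, and hence $\lambda=0$. Taking $f=1$ in (4.5) gives $\mu=0$.

The claim now says that $Z$ is a $0$-set. So $Z\subset\Sigma$ by Lemma 4.3. But $D\cap\Sigma=\emptyset$, because $K\supset C(t)$. Thus $V=0$ as well, a contradiction. ∎

**Proposition 4.6.** *Let $R_0\subset\widehat\Sigma_e$ be compact, and let $\eta>0$ be sufficiently small. There are a smooth $G$-invariant function $F\ge0$ and a regular value $c>0$ such that, with $S=Q\cap\{F=c\}$:*

(a) *$F=0$ on $C(t)$ for some $t>0$, and $Q\cap\{F\le c\}\subset\Sigma\cup C(\eta)$;*

(b) *$\mathcal LF>0$ on $Q\cap\{F>0\}$;*

(c) *for each $y\in R_0$, the segment $\{y\}\times(0,\eta)$ meets $S$ exactly once, and $\partial_sF>0$ at that point;*

(d) *$|S|\le|e|+\eta$.*

*Proof.* We may assume that $R_0$ is $G$-invariant. Choose an open $G$-set $R$ with $R_0\subset R\Subset\widehat\Sigma_e$, and let $\eta<\min(s_R,\sigma_e)$.

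By Lemma 2.3(a), choose $r>0$ and a set $E'$ with $C(3r)\subset E'\subset C(\eta)$ and $\operatorname{Per}(E')\le|e|+\eta$. Choose $h>0$ so small that $K=K_h\subset Q(r)$ and Lemma 4.4 applies.

*A local barrier.* Let $\zeta:\widehat\Sigma_e\to[0,1]$ be smooth and $G$-invariant, with $\zeta=0$ on $R_0$ and $\zeta=1$ outside a compact subset of $R$. For small $a>0$, put
$$\psi=s-w(y)-a\zeta(y),\qquad T=\{y\in\overline R,\ |s-w(y)|\le a\}.$$
The level sets of $\psi$ have positive mean curvature in $T$. So $\tilde\psi=\exp(\Lambda\psi)-1$ satisfies $\mathcal L\tilde\psi>0$ on $T$ when $\Lambda$ is large.

The set $K\cap T\cap\{\psi\ge0\}=\{\zeta=0,\ s=w\}$ is a compact subset of the interior of $T$. Let $\xi\ge0$ be a $G$-invariant cutoff supported in that interior and equal to $1$ on an open neighborhood $O$ of this set. Put $F_1=\xi\,\chi(\tilde\psi)$. Then $F_1=0$ on $K$.

The compact set $B_0=(T\cap\{\psi\ge0\})\setminus O$ is disjoint from $K$. Outside $B_0$ we have $\mathcal LF_1\ge0$, with strict inequality where $F_1>0$.

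*The global barrier.* Apply Lemma 4.5 to
$$B=B_0\ \cup\ \big(\{y\in R_0,\ w\le s\le\eta\}\setminus O\big)\ \cup\ \big(Q\cap\{d\ge2r\}\big),$$
and put $F=F_1+\Lambda'\chi(f)$. Since $\mathcal L(\chi\circ f)$ has a positive minimum on $B_0$, property (b) holds for large $\Lambda'$. Also $F=0$ on $K$ and $F>0$ on $B$. So for small $c$ we have $Q\cap\{F\le c\}\subset\Sigma\cup C(2r)$, which gives (a).

Over $R_0$, the function $F$ vanishes for $s\le w$ and is positive for $w<s\le\eta$. Near $s=w$ it equals $\chi(\exp(\Lambda(s-w))-1)$, because $f<0$ there. So (c) holds for all small $c$. By Sard's theorem we may take $c$ regular.

*The area bound.* For $\beta>0$, let $X=\nabla F/\sqrt{|\nabla F|^2+\beta}$. Its divergence is a positive multiple of a convex combination of $\Delta F$ and $\operatorname{tr}_P\nabla^2F$, for a hyperplane $P\perp\nabla F$. Both are positive where $\mathcal LF>0$. The divergence theorem on $E'\cap\{F>c\}$ gives $\int_S|X|\le\operatorname{Per}(E')$. Letting $\beta\to0$ proves (d). ∎

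## 5. Equivariant widths

Let $N^{n+1}$ be a compact Riemannian $G$-manifold, possibly with boundary, whose orbits have codimension at least $3$. Let $H^1_G(N)$ be the space of invariant $H^1$ functions.

A *$p$-sweepout* is a continuous odd map $\Phi:\mathsf X\to H^1_G(N)$. Here $\mathsf X$ is a finite simplicial complex with a free simplicial involution whose class $\alpha\in H^1(\mathsf X/\pm;\mathbb Z_2)$ satisfies $\alpha^p\ne0$. Put
$$c_p(\varepsilon,N)=\inf_\Phi\max_{\mathsf X}\mathbf E_\varepsilon\circ\Phi,\qquad\omega_p(N)=\liminf_{\varepsilon\to0}c_p(\varepsilon,N).$$
The width $\omega_p$ is monotone under inclusion of domains. Under a bi-Lipschitz change of metric with constant close to $1$, it changes by a factor close to $1$.

The functional $\mathbf E_\varepsilon$ on $H^1_G(N)$ is even and $C^2$, satisfies the Palais–Smale condition, and has Fredholm Hessians. Sweepouts may be restricted to their $p$-skeleta. So the standard min-max theorem with index bound applies ([Gh, Chapter 10], as used in [GG, Theorem 3.3]):

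**(Q5)** If $c_p(\varepsilon,N)<\mathbf E_\varepsilon(0)$, there is a critical point $u\in H^1_G(N)$ at level $c_p(\varepsilon,N)$ whose Morse index in $H^1_G(N)$ is at most $p$.

By averaging test functions, $u$ solves the Allen–Cahn equation with Neumann boundary condition. It is smooth, and $|u|\le1$.

It also has property $(I_p)$ in the interior. Indeed, suppose $\phi$ is compactly supported in an open $G$-set and has negative second variation. Then so does the invariant function $\bar\phi=(\int_G\phi^2\circ\gamma\,d\gamma)^{1/2}$, because $|\nabla\bar\phi|^2\le\int_G|\nabla\phi|^2\circ\gamma\,d\gamma$.

Suppose $\omega_p(N)<\infty$. Since $\mathbf E_\varepsilon(0)\to\infty$, we obtain such solutions $u_k$ with $\varepsilon_k\to0$ and energy tending to $\omega_p(N)$. We call a limit $V$ in the interior of $N$ a *min-max varifold*. By Lemma 2.2, it is a regular $G$-varifold with property $(I_p)$. Its mass is $\omega_p(N)$ provided no energy concentrates on $\partial N$.

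**Lemma 5.1.** *Suppose a min-max varifold has compact support in an open $G$-set that is identified, isometrically and equivariantly, with an open subset of $U$. Then its mass belongs to $\mathcal S$.*

*Proof.* By Proposition 3.4(i), the varifold is zero or equals $m[\Gamma]$ with $\Gamma\in\mathcal M_U$. If $m$ is even, we are done. If $m$ is odd, the invariant function $u_\infty$ changes sign across $\operatorname{Reg}\Gamma$, by (Q4). Then $\Gamma$ has two sides, so $a(\Gamma)=|\Gamma|$. ∎

The following estimates adapt arguments of Gromov, Guth, Gaspar–Guaraco and Song; see [Gut, GG, So].

**Lemma 5.2.**

(a) *Let $N_1,N_2\subset N$ be compact $G$-domains, each with some $G$-metric, and let $\lambda>0$. Suppose $\mathbf E_\varepsilon(u;N)\ge\mathbf E_\varepsilon(u;N_1)+\lambda\mathbf E_\varepsilon(u;N_2)$ for all $u$ and $\varepsilon$. Then*
$$\omega_{p+1}(N)\ge\omega_p(N_1)+\lambda\,\omega_1(N_2).$$

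(b) *$\omega_1(N)>0$. If $S^n$ is closed and $G$-connected, then $\liminf_{L\to\infty}\omega_1(S\times[0,L])\ge|S|$.*

(c) *Let $Y\subset N$ be a compact $G$-set whose $\varepsilon$-neighborhood has volume at most $b\varepsilon$ for small $\varepsilon$. Suppose $N\setminus Y$ is a finite disjoint union of open $G$-sets $\Omega_j$. Suppose each $\Omega_j$ carries a bounded, locally Lipschitz $G$-function $f_j$, with $|\nabla f_j|=1$ almost everywhere and level sets of area at most $a$. Then, with an absolute constant $C_0$,*
$$\omega_p(N)\le pa+C_0b.$$

*Proof.* (a) Suppose a $(p+1)$-sweepout has maximal energy less than $c_p(\varepsilon,N_1)+\lambda c_1(\varepsilon,N_2)$. After subdivision, $\mathsf X$ is a union of two invariant subcomplexes. On the first, the energy in $N_1$ is less than $c_p(\varepsilon,N_1)$, so $\alpha^p$ vanishes there. On the second, the energy in $N_2$ is less than $c_1(\varepsilon,N_2)$, so $\alpha$ vanishes there. Hence $\alpha^{p+1}=0$, a contradiction.

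(b) We may assume that $N$ is $G$-connected and $\omega_1(N)<\infty$. Every $1$-sweepout contains a function of mean zero, since otherwise the sign of the mean would trivialize the double cover. The Modica–Mortola compactness theorem and lower bound [Mo] give a $G$-set $E$ of half the total volume, with relative perimeter at most $\omega_1(N)$. So $\omega_1(N)>0$.

Now let $N=S\times[0,L]$, and suppose $\operatorname{Per}(E)\le|S|$. Let $m(\tau)$ be the fraction of $S\times\{\tau\}$ that lies in $E$. The isoperimetric inequality for invariant subsets of $S$ gives $\int\min(m,1-m)\,d\tau\le C(S)$. Also $\int m\,d\tau=L/2$.

So for any $\eta>0$ and large $L$, both $\{m<\eta\}$ and $\{m>1-\eta\}$ have positive measure. Comparing a slice of each kind gives $\operatorname{Per}(E)\ge(1-2\eta)|S|$.

(c) Add constants to the $f_j$ so that their ranges are disjoint, and call the resulting function $f$. Let $q(t)=\tanh(t/\sqrt2)$. For a real polynomial $\pi\ne0$ of degree at most $p$, let $Z_\pi$ be its set of complex roots, and put
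$$v_\pi(t)=\operatorname{sgn}(\pi(t))\;q\big(\operatorname{dist}(t,Z_\pi)/\varepsilon\big),\qquad q(\infty)=1.$$
Since $q'$ decreases on $[0,\infty)$,
$$e_\varepsilon(v_\pi)\le\sum_{z\in Z_\pi}\varepsilon^{-1}q'\big((t-\operatorname{Re}z)/\varepsilon\big)^2.$$
So $\int_{\mathbb R}e_\varepsilon(v_\pi)\le p\,c_\Psi$.

Put $u_\pi=\min(1,\operatorname{dist}(\cdot,Y)/\varepsilon)\;v_\pi\circ f$. Within distance $\varepsilon$ of $Y$, its energy density is at most $C/\varepsilon$. Elsewhere we use the coarea formula. This gives $\mathbf E_\varepsilon(u_\pi)\le pa+C_0b$.

On the unit sphere $S^p$ of polynomials, the map $\pi\mapsto u_\pi$ is odd and continuous into $L^2$. Apply the Neumann heat semigroup for a short time. This makes the map continuous into $H^1_G$. It does not increase the Dirichlet energy, and it changes the potential term by a uniformly small amount. ∎

For every $a>0$, the manifold $M$ carries data as in (c). To see this, cover $M$ by finitely many tubes about orbits, so thin that all concentric tubes have boundary area at most $a$. Let $Y_a$ be the union of their boundaries. Assign each point off $Y_a$ to the first tube containing it, and let $f_j$ be the distance to the central orbit. In particular,
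$$\omega_p(M)=o(p).\tag{5.1}$$

## 6. Proof of Theorem A when $U=M$

By Lemma 5.1, $\omega_p(M,g)\in\mathcal S$ for all $p$. We show that these widths increase strictly, using a perturbation in the spirit of [IMN].

The union of the finitely many members of $\mathcal M$ is a closed null $G$-set. Choose a smooth $G$-function $b\ge0$ supported in its complement, with $b=1$ on a compact $G$-domain $B$. Put $g_\lambda=\exp(-2\lambda b)\,g$.

Fix $p$, and let $V_\lambda$ be a min-max varifold for $g_\lambda$. By Lemma 2.2, along a sequence $\lambda\downarrow0$ these converge to a regular $G$-varifold for $g$. Its support avoids $\operatorname{spt}b$. So $\operatorname{spt}V_\lambda$ eventually avoids $\operatorname{spt}b$ too, and $\omega_p(M,g_\lambda)\in\mathcal S$ by Lemma 5.1.

Since $\mathcal S$ is discrete and the widths are continuous in the metric, $\omega_p(M,g_\lambda)=\omega_p(M,g)$ for some $\lambda>0$.

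The conformal change multiplies the two terms of the energy by $\exp(-(n-1)\lambda b)$ and $\exp(-(n+1)\lambda b)$. Both factors are at most $\exp(-\lambda b)$. So Lemma 5.2(a) and (b) give
$$\omega_{p+1}(M,g)\ge\omega_p(M,g_\lambda)+(1-\exp(-\lambda))\,\omega_1(B,g)>\omega_p(M,g).$$
A strictly increasing sequence in $\mathcal S$ grows at least linearly. This contradicts (5.1).

## 7. Proof of Theorem A when $U$ has ends

### Step 1. Smooth domains

For each end $e$, apply Proposition 4.6 along a compact exhaustion $R_{e,i}$ of $\widehat\Sigma_e$, with $\eta_i\to0$. This gives functions $F_{e,i}$ and values $c_{e,i}$. Put
$$U_i=U\setminus\bigcup_e\big(C_e(\sigma_e)\cap\{F_{e,i}<c_{e,i}\}\big),\qquad U^0=U\setminus\bigcup_eC_e(\sigma_e).$$
Then $U_i$ is a compact smooth $G$-domain. Let $S_i=\partial U_i$, and let $A_i$ be the largest area of a $G$-component of $S_i$.

By property (c), $S_i$ contains a graph over a fixed disc, so $A_i\ge a_0$ for some $a_0>0$. By property (d), the areas $|S_i|$ are bounded, and along a subsequence
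$$A_i\to A,\qquad0<A\le\max_e|e|.\tag{7.1}$$

### Step 2. Long necks

Fix $i$ until Step 6, and write $S=S_i$. Let $t$ be the distance from $S$ in $U_i$. Choose $\delta_0>0$ such that $g=dt^2+g_t$ on a collar $S\times[0,\delta_0]$ disjoint from $U^0$. By property (b), we may assume that the slices have mean curvature $H_t=\operatorname{div}\partial_t>0$.

Choose $\delta=\delta_i<\min(\delta_0,1/i)$ so small that:

- **(D1)** for each $e$, the maximum of $F_{e,i}$ on $C_e(\sigma_e)\cap\{t\le\delta\}$ is less than its infimum on $(C_e(\sigma_e)\cap U_i)\setminus\{t\le\delta_0\}$;
- **(D2)** for $t\le\delta$, the slice $(S,g_t)$ has area at most $2|S|$, and its $G$-components have area at most $A_i+1/i$;
- **(D3)** $C_1\sqrt\delta\le1/i$, where $C_1$ is the constant in Step 5, which depends only on $U_i$ and $\delta_0$.

Let $\theta$ be a smooth function with $\theta(\tau)=0$ for $\tau\le-\delta$, with $\theta(\tau)=\tau$ for $\tau\ge\delta$, and with $0<\theta'\le1$ for $\tau>-\delta$. For large $L$, let $\varphi$ be smooth with $\varphi=1$ for $\tau\ge0$, with $\varphi'>0$ on $[-L,0)$, and with $\|\varphi-1\|_{C^3}\le\delta/L$.

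Attach $S\times[-L,0]$ to $U_i$, and extend the coordinate $t$ to a coordinate $\tau\in[-L,\delta_0]$. Define two $G$-metrics that equal $g$ outside $\{\tau<\delta\}$:
$$N^L:\ \ d\tau^2+g_{\theta(\tau)},\qquad\qquad\widetilde N^L:\ \ d\tau^2+\varphi(\tau)^2g_{\theta(\tau)}.$$
In $\widetilde N^L$, every slice has mean curvature
$$\widetilde H=n\varphi'/\varphi+\theta'H_\theta>0.\tag{7.2}$$

Put $\omega_{p,i}=\lim_{L\to\infty}\omega_p(N^L)$, which exists by monotonicity. It also equals $\lim_{L\to\infty}\omega_p(\widetilde N^L)$. We claim that
$$\omega_{p+1,i}\ge\omega_{p,i}+A_i,\qquad\omega_{p,i}\le p(A_i+1/i)+C,\tag{7.3}$$
with $C$ independent of $p$ and $i$.

For the first inequality, split $N^{2L}$ into $N^L$ and a product cylinder of length $L$. Apply Lemma 5.2(a) and (b), using the largest $G$-component of the cylinder.

For the second, apply Lemma 5.2(c). Let $Y$ consist of the slice $\{\tau=\delta\}$ and the part of $Y_{a_0}$ in $U_i\setminus\{t<\delta\}$. Use the function $\tau$ on each $G$-component of $\{\tau<\delta\}$, and the distances to orbits elsewhere. By (D2), the level sets have area at most $A_i+1/i$. The constant $b$ is bounded independently of $i$ and $L$.

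### Step 3. No energy reaches the boundary

Fix $p$. Let $V$ be a min-max varifold of $\widetilde N^L$, arising from solutions $u_k$. For large $L$ its mass is at most $\omega_{p,i}+1$.

If $\operatorname{spt}V$ met every slice with $-L+1\le\tau\le-2$, monotonicity would give it mass at least $c(S)L$. So for large $L$ it avoids a neighborhood of some such slice $\{\tau=\tau_0\}$.

The tensor $T_k=e_{\varepsilon_k}(u_k)\,\mathrm{Id}-\varepsilon_k\,du_k\otimes du_k$ is divergence free. Let $X=\varphi\,\partial_\tau$ on $\{\tau\le\tau_0\}$, and cut $X$ off within the neighborhood just found. The energy in the cutoff region tends to zero.

On $\{\tau\le\tau_0\}$ the metric is a warped product, so $\nabla X=\varphi'\,\mathrm{Id}$. Hence $\langle T_k,\nabla X\rangle\ge(n-1)\varphi'e_{\varepsilon_k}(u_k)$ there. The Neumann condition gives
$$\int\langle T_k,\nabla X\rangle=-\int_{\{\tau=-L\}}\varphi\,e_{\varepsilon_k}(u_k)\le0.$$
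So the energy in $\{\tau\le\tau_0\}$ tends to zero. Therefore $V$ has compact support in the interior, and its mass is $\omega_p(\widetilde N^L)$.

### Step 4. Every nonempty open and closed subset of $\operatorname{spt}V$ meets $U^0$

Such a subset $Z$ is a $0$-set in $\widetilde N^L$. Suppose it avoids $U^0$. We may then assume that it lies in the part of $\widetilde N^L\setminus U^0$ belonging to a single end $e$.

Suppose $Z\not\subset\{\tau\le\delta_0\}$. By (D1), the maximum of $F_{e,i}$ on $Z\setminus\{\tau<\delta\}$ is attained outside $\{\tau\le\delta\}$. There the metric is $g$ and $\mathcal LF_{e,i}>0$, a contradiction.

So $Z\subset\{\tau\le\delta_0\}$. At a maximum of $\tau$ on $Z$, the inequalities (4.1) and (7.2) contradict each other.

### Step 5. Moving $V$ back to $U_i$

In this step, constants depend only on $U_i$ and $\delta_0$, and not on $\delta$, $L$ or $p$. Write $\mathbf M(V)$ for the mass of $V$.

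We have $|\nabla^2\tau|\le C\delta/L$ on $\{\tau\le-\delta\}$, and $|\nabla^2\tau|\le C$ on $\{|\tau|\le\delta\}$. Testing stationarity with smooth approximations of $(\delta-\tau)_+\partial_\tau$ gives
$$\int_{\{\tau<\delta\}}|\nabla^P\tau|^2\,dV\le C\delta\,\mathbf M(V).\tag{7.4}$$

Define a varifold $V^*$ on $(U_i,g)$ by pushing forward the measure $V$ as follows. Outside $\{\tau<\delta\}$, use the identity. Send any hyperplane at a point $(y,\tau)$ with $\tau<\delta$ to the tangent plane of the slice at $(y,\theta(\tau))$. Then $V^*$ has the same mass as $V$.

Let $X$ be a smooth vector field on $U_i$ with $\|X\|_{C^1}\le1$ and $\langle X,\partial_t\rangle\ge0$ on $S$. In the collar, write $X=Y+f\partial_t$ with $Y$ tangent to the slices. Define $\widetilde X$ on $\widetilde N^L$ by
$$\widetilde X=Y(y,\theta(\tau))+f(y,\theta(\tau))\,\partial_\tau\quad\text{for }\tau\le\delta,$$
and by $\widetilde X=X$ elsewhere.

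Since $\theta'\le1$, we have $|\nabla\widetilde X|\le C$. So $\operatorname{div}_P\widetilde X$ differs from the divergence of $\widetilde X$ along the slice by at most $C|\nabla^P\tau|$. For $\tau<\delta$,
$$\operatorname{div}_{\rm slice}X\,(y,\theta(\tau))-\operatorname{div}_{\rm slice}\widetilde X\,(y,\tau)=f\cdot\big((1-\theta')H_\theta-n\varphi'/\varphi\big)\ge-C\delta.$$
Here we used $f\ge-C\delta$ and $(1-\theta')H_\theta\ge0$.

Now $\delta V(\widetilde X)=0$. So (7.4), Cauchy–Schwarz and (D3) give
$$\delta V^*(X)\ge-C_1\sqrt\delta\;\mathbf M(V)\ge-\mathbf M(V)/i.\tag{7.5}$$

### Step 6. The limiting widths lie in $\mathcal S$

By (7.3), after passing to a diagonal subsequence, $\omega_{p,i}\to\bar\omega_p$ for every $p$. The limits satisfy
$$\bar\omega_{p+1}\ge\bar\omega_p+A,\qquad\bar\omega_p\le pA+C.\tag{7.6}$$

Fix $p$. For each $i$, choose $L$ so large that Step 3 applies and $|\omega_p(\widetilde N^L)-\omega_{p,i}|\le1/i$. Call the resulting varifolds $V_i$ and $V_i^*$. Their masses tend to $\bar\omega_p$.

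On each relatively compact open subset of $U$, for large $i$, the varifolds $V_i$ and $V_i^*$ coincide and are stationary and integral for $g$. So a subsequence of $V_i^*$ converges locally in $U$ to a stationary integral varifold $V_\infty$.

Let $X=\xi\,\partial_s$ be a normal field. It has bounded $C^1$ norm on $U$. By Proposition 4.6(c), for large $i$,
$$\langle X,\partial_t\rangle=\xi\,\partial_sF_{e,i}/|\nabla F_{e,i}|\ge0\quad\text{on }S_i\cap\operatorname{spt}X.$$
So (7.5) implies (3.1). By Lemma 3.1, $\operatorname{spt}V_\infty$ is compact in $U$.

Choose $r>0$ such that, for every end $e$, we have $2r<\sigma_e$ and $\operatorname{spt}V_\infty\cap C_e(2r)=\emptyset$. For large $i$, the support of $V_i$ avoids the compact sets $C_e(2r)\cap\{d=r\}$. The part of $\operatorname{spt}V_i$ lying in the necks and in the sets $C_e(r)$ is therefore open and closed in $\operatorname{spt}V_i$. It avoids $U^0$, so it is empty by Step 4.

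Lemma 5.1 now shows that $\mathbf M(V_i)\in\mathcal S$. Since $\mathcal S$ is closed, $\bar\omega_p\in\mathcal S$.

### Step 7. The contradiction

By (7.6), the sequence $\bar\omega_p-pA$ is nondecreasing and bounded. Let $\beta$ be its limit. Choose $p_0\in\mathbb Z$ with
$$x:=p_0A+\beta\in(0,A].$$

Since $\mathcal M_U$ is finite, simultaneous Dirichlet approximation gives integers $q_k\to\infty$ with $\operatorname{dist}(q_kA,\,a(\Gamma)\mathbb Z)\to0$ for every $\Gamma\in\mathcal M_U$. For large $k$, the numbers
$$\bar\omega_{p_0+q_k}=x+q_kA+o(1)$$
are nonzero elements of $\mathcal S$. Along a subsequence they lie in $a(\Gamma)\mathbb Z$ for one fixed $\Gamma\in\mathcal M_U$. It follows that $x\in a(\Gamma)\mathbb Z$.

But (7.1) and Proposition 3.4(ii) give $0<x\le A<a(\Gamma)$, a contradiction.

Both cases are impossible, so $\mathcal M$ is infinite. This proves Theorem A. Corollary B is the case of the trivial group. ∎
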